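\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{tha}{Theorem A}
\newtheorem*{thb}{Theorem B}
\newtheorem*{example*}{Example}
\def\CC{\mathbb C}
\def\QQ{\mathbb Q}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cO{\mathcal O}
\def\cS{\mathcal S}
\def\bff{\mathbf f}
\def\fp{\mathfrak p}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\trdeg}{trdeg}

\begin{document}
\title[A Malmquist theorem of arbitrary order]{A Malmquist theorem of arbitrary order through the GCD method}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020 {\it Mathematics Subject Classification}: Primary 34M05; Secondary 30D35, 34M55}

\begin{abstract}
We use the GCD method to obtain a Malmquist theorem for algebraic differential equations of any order with small coefficients. If one meromorphic solution satisfies no equation of lower order, then the neighbouring solutions are meromorphic near every point outside a negligible set. If the equation has no Laurent solution with the full number of free parameters, then its meromorphic solutions with a given proportion of poles satisfy a single equation of lower order. As an application, for $n\ge3$ the admissible solutions of a nonlinear equation $w^{(n)}=P(z,w)$ all come from finitely many equations of first order.
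\end{abstract}

\maketitle

\section{Motivations}

Suppose that an algebraic differential equation has one solution that is meromorphic in $\CC$. What does this say about the equation? In the first order the answer is classical.

\begin{tha}[Malmquist \cite{Mal}]
Let $R$ be a rational function. If $w'=R(z,w)$ has a transcendental meromorphic solution, then $R$ is a polynomial in $w$ of degree at most two.
\end{tha}

Thus a single solution rules out movable branch points. It is an old problem to find a counterpart of Theorem A in higher order; see \cite{Er82} and \cite{La} for the classical partial results. The natural candidate for the conclusion is the condition of Kowalevski \cite{Ko}, on which the Painlev\'e test is based: an equation of order $n$ should have Laurent solutions with a movable pole and $n-1$ further free parameters. This condition is normally derived from a hypothesis on \emph{all} solutions (see \cite{ARS}, \cite{AvM}). The question is whether one solution already forces it, unless that solution comes from an equation of lower order.

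When the Laurent solutions have no free parameter, the following is known.

\begin{thb}[Eremenko \cite{Er06}; see also \cite{ELN}]
Suppose that an autonomous algebraic differential equation has only one term of top degree, and only finitely many formal Laurent solutions with a pole at $0$. Then each meromorphic solution is elliptic, rational, or a rational function of some $e^{cz}$.
\end{thb}

The proof finds two poles with the same expansion, and hence a period. It breaks down as soon as a free parameter appears or the equation depends on $z$. Particular equations have been treated by means of a first integral \cite{ELN} or of small auxiliary functions \cite{HW}, and the case $P(w^{(n)},w)=0$ was recently completed in \cite{ENZ} and \cite{Mar}. The closest general result is due to Guillot \cite{Gu}: a rational vector field on a projective surface with one Zariski dense single-valued solution is, up to a birational map, holomorphic or compatible with a fibration. His proof uses the theory of foliations on surfaces. For general equations of order three or more we know of no answer.

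This paper answers the question in every order by the GCD method. The method began with Corvaja and Zannier \cite{CZ}, and we follow the form it takes in the work of Ru and Wang \cite{RW}. They consider functions $u_i$ with small logarithmic derivatives. A multiple zero of $G(\mathbf u)$ is a common zero of $G(\mathbf u)$ and $D_{\mathbf u}(G)(\mathbf u)$, where the polynomials $G$ and $D_{\mathbf u}(G)$ are coprime, so the GCD theorem of Levin and Wang \cite{LW} makes such points rare. Consequently a curve can seldom meet a ramification divisor.

We replace the equations $u_i'=\lambda_iu_i$ by arbitrary algebraic differential equations. A point where the solution stays single-valued while its neighbours branch is again an event of codimension two. The theorem of \cite{LW} no longer applies, and the relevant points lie in the singular locus of the equation. We therefore measure codimension in the space of Laurent series and prove a GCD theorem there (Theorem \ref{gcd}).

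Several ingredients have precedents. Differentiation is used to bound intersections in codimension two in \cite{CZ} and \cite{Ya}, and our auxiliary polynomial is of the kind used in the Schneider--Lang method. The recursion for the Laurent coefficients is due to Hurwitz, and the control of its denominators imitates the arithmetic estimates of Popken and Mahler (see \cite{Mah}). Musette and Conte \cite{MC} search for first order subequations by linear algebra on Laurent series.

\section{Statement of the results}

We use the standard notation of Nevanlinna theory \cite{La}, and write $N^{(1)}(r,f)$ for the counting function of the distinct poles of $f$. Throughout, $K$ is a field of meromorphic functions on $\CC$ that contains $\CC$ and is closed under differentiation.

Let $\bff=(f_1,\dots,f_l)$ be meromorphic functions, not all constant, and put $T(r)=\max_iT(r,f_i)$. We write $S(r)$ for any quantity that is $o(T(r))$ outside a set of finite measure, and $\le_{\rm exc}$ for an inequality valid outside such a set. We call $\bff$ \emph{admissible} if $T(r,a)=S(r)$ for all $a\in K$. For a single function and $K=\CC(z)$, this means that the function is transcendental. A closed discrete set $\cS\subset\CC$ is \emph{negligible} if its counting function satisfies $N(r,\cS)=S(r)$.

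For $\Omega\in K[w_0,\dots,w_n]$ put $\Omega[f]=\Omega(f,f',\dots,f^{(n)})$. The polynomial $\Omega$ has order $n$ if it involves $w_n$. The \emph{differential order} of $f$ is the least order of a nonzero $\Omega$ with $\Omega[f]=0$. It equals $\trdeg_KK\langle f\rangle$, where $K\langle f\rangle=K(f,f',f'',\dots)$.

Let $f$ solve an equation $\Omega$ of order $n$. A point $z_1$ is \emph{ordinary} if $f$ and the coefficients of $\Omega$ are holomorphic at $z_1$ and $\Omega_{w_n}[f](z_1)\ne0$, where $\Omega_{w_k}=\partial\Omega/\partial w_k$. A point $z_0$ is \emph{stable} if there are a disc $\Delta$ centred at $z_0$ and an ordinary point $z_1\in\Delta$ with the following property: every germ of solution at $z_1$ whose $n$-jet is close enough to that of $f$ extends meromorphically to $\Delta$.

\begin{theorem}\label{stable}
Let $\Omega$ be irreducible of order $n\ge1$, and let $f$ be an admissible solution of differential order $n$. Then the points that are not stable form a negligible set.
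\end{theorem}

The exceptional set cannot be removed. In particular, at this level of generality the global conclusion of Theorem A, that no solution has a movable branch point, is false.

\begin{example*}
Let $K=\CC(z)$, $t=e^z-1$ and $f=(J_0'/J_0)(t)$, with $J_0$ the Bessel function. Then $t'=t+1$ and $f'=-(t+1)(f^2+f/t+1)$. Since $f$ has infinite order of growth, Gol'dberg's theorem \cite[Ch.~11]{La} shows that its differential order is two. Its minimal equation is also satisfied when $J_0$ is replaced by $J_0+\eta Y_0$. For $\eta\ne0$ these solutions branch at the points $2\pi ik$, so none of these points is stable.
\end{example*}

To state Kowalevski's condition we use expansions at a generic point. For $a\in K$ put $a^\tau=\sum_{j\ge0}a^{(j)}s^j/j!\in K[[s]]$. If $\cA$ is a commutative $K$-algebra and $\phi\in\cA((s))$, let $\Omega\{\phi\}$ be obtained from $\Omega$ by replacing each coefficient $a$ by $a^\tau$ and each $w_k$ by $d^k\phi/ds^k$.

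A \emph{formal solution} is a series $\phi\in\kappa((s))$, over some field $\kappa\supset K$, with $\Omega\{\phi\}=0$. Its \emph{number of parameters} is the transcendence degree over $K$ of the field generated by its coefficients. The position of the centre is not counted. A formal solution with a pole has at most $n-1$ parameters (Lemma \ref{param}), and we call it \emph{principal} if it has $n-1$.

\begin{theorem}\label{reduce}
Let $\Omega$ be irreducible of order $n\ge1$ and without principal solutions. For every $\epsilon>0$ there is a nonzero $Q\in K[w_0,\dots,w_{n-1}]$, depending only on $\Omega$ and $\epsilon$, such that every admissible solution $f$ with $Q[f]\not\equiv0$ satisfies
\[
N^{(1)}(r,f)\le_{\rm exc}\epsilon\,T(r,f).
\]
In particular, an irreducible equation of order $n$ has a principal solution as soon as it has one admissible solution of differential order $n$ whose poles are not negligible.
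\end{theorem}

Some condition on the poles is needed, as linear equations show. It holds automatically for the following class.

\begin{corollary}\label{structure}
Let $\Omega=aw_0^D+\Omega^*$ have order $n\ge1$, with $a\in K^*$ and $\deg\Omega^*<D$. There are finitely many irreducible equations $\Omega_1,\dots,\Omega_k$ over $K$ such that
\begin{enumerate}
\item[\rm(i)] every admissible solution of $\Omega$ solves some $\Omega_j$;
\item[\rm(ii)] each $\Omega_j$ has a principal solution, which also solves $\Omega$.
\end{enumerate}
Hence, if the formal solutions of $\Omega$ with a pole have at most $d$ parameters, then each $\Omega_j$ has order at most $d+1$.
\end{corollary}

For $\Omega=w_1-P(w_0)$ with $\deg P\ge2$, a formal solution with a pole exists only if $\deg P=2$, and we recover Theorem A for such equations. For $K=\CC$ and $d=0$ we obtain the first order equations behind Theorem B. For $K=\CC$ and $d=1$ we obtain autonomous equations of order at most two, to which \cite{Gu} applies. The next result treats the direct analogue of Malmquist's equation.

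\begin{theorem}\label{binomial}
Let $n\ge3$ and let $P\in K[w]$ have degree at least two. There are finitely many first order equations over $K$ such that every admissible solution of $w^{(n)}=P(w)$ satisfies one of them.
\end{theorem}

For $K=\CC(z)$, Gol'dberg's theorem then shows that all meromorphic solutions have finite order of growth. The first Painlev\'e equation shows that Theorem \ref{binomial} fails for $n=2$.

Finally, we carry the estimates for common and multiple zeros in \cite{LW} and \cite{RW}, counted without multiplicity, over to solutions of differential equations.

\begin{theorem}\label{zeros}
{\rm(a)} Let $(f,g)$ be admissible, with $fg\not\equiv0$ and with finite differential orders $n_1,n_2$. If $\trdeg_KK\langle f,g\rangle=n_1+n_2$, then the common zeros of $f$ and $g$ form a negligible set.

{\rm(b)} Let $P,G\in K[w_0,\dots,w_{n-1}]$, with $G$ nonconstant and square-free. Let $f$ be an admissible solution of $f^{(n)}=P[f]$ of differential order $n$. Then the multiple zeros of $G[f]$ that are not poles of $f$ form a negligible set.
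\end{theorem}

For instance, distinct solutions of $w''=6w^2+z$ and their first derivatives are algebraically independent over $\CC(z)$ by \cite{Ni}. So two of them share only a negligible set of poles, or of $a$-points for a given $a\in\CC$. Moreover, the multiple $a$-points of each solution are negligible.

\section{Some preliminaries and the GCD theorem}

\subsection{Preliminaries}
Let $\bff$ be admissible. We write differential polynomials in $\bff$ with variables $w_{i,k}$ standing for $f_i^{(k)}$. Let $y=(y_1,\dots,y_n)$ be a list of such variables. The lemma on the logarithmic derivative gives $T(r,f_i^{(k)})\le(k+1)T(r)+S(r)$. Hence
\begin{equation}\label{height}
T(r,Q[\bff])\le C_y\,m\,T(r)+S(r)\qquad(Q\in K[y],\ \deg Q\le m),
\end{equation}
where $C_y$ depends only on $y$.

Let $g\not\equiv0$ belong to $K\langle\bff\rangle$. By the first main theorem, the points where $|\ord g|>J$ have counting function at most $2T(r,g)/J+O(1)$. A set whose counting function is $\le_{\rm exc}\epsilon T(r)$ for every $\epsilon>0$ is negligible. Letting $J\to\infty$ we obtain:
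\begin{equation}\label{shrink}
\begin{gathered}
\text{a non-negligible set has a non-negligible subset}\\
\text{on which $\ord g$ is constant.}
\end{gathered}
\end{equation}

\begin{lemma}\label{param}
Let $\phi\in\kappa((s))$ be a formal solution of a nonzero equation of order $e$. Let $F_\phi$ be the field generated by $K^\tau$, $\phi$ and the derivatives of $\phi$, and put $\cO_\phi=F_\phi\cap\kappa[[s]]$. Then the residue field of $\cO_\phi$ is the field generated over $K$ by the coefficients of $\phi$. If the valuation $\ord_s$ is nontrivial on $F_\phi$, then $\phi$ has at most $e-1$ parameters.
\end{lemma}

\begin{proof}
The residue field contains $K$ and is contained in the field of coefficients. Since $\cO_\phi$ is closed under $d/ds$, all the coefficients of an element of $\cO_\phi$ are residues. One of $\phi$ and $1/\phi$ lies in $\cO_\phi$, and the first assertion follows. Next, $F_\phi$ has transcendence degree at most $e$ over $K^\tau$, and $\ord_s$ is trivial on $K^\tau$. Passing to the residue field of a nontrivial valuation lowers the transcendence degree by at least one.
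\end{proof}

We shall use the following fact several times. Elements $x_1,\dots,x_k$ of a $K$-algebra are algebraically independent over $K$ if and only if they are so modulo some prime ideal. Indeed, if they are independent, the localization at $K[x_1,\dots,x_k]\setminus\{0\}$ is a nonzero ring and so has a prime ideal. The converse is clear.

For a closed discrete set $\cS$, let $\cB(\cS)$ be the ring of functions $\cS\to\CC$ modulo those that vanish outside a negligible set. It is nonzero when $\cS$ is not negligible. The zeros and poles of each $a\in K^*$ are negligible, so evaluation makes $\cB(\cS)$ a $K$-algebra. A prime ideal of $\cB(\cS)$ consists of the functions whose zero set belongs to an ultrafilter on $\cS$ containing no negligible set.

Write $f_i(z_0+s)=\sum_jc_{i,j}(z_0)s^j$. If the orders of the poles of $\bff$ are bounded on $\cS$, the functions $c_{i,j}$ define the \emph{expansion} $\phi\in\cB(\cS)((s))^l$ of $\bff$ along $\cS$. For every differential polynomial $Q$, the series $Q\{\phi\}$ is the expansion of $Q[\bff]$. The reduction of $\phi$ modulo a prime is called a \emph{limit expansion}. It solves every equation that $\bff$ solves. A condition on the vanishing or nonvanishing of finitely many coefficients of such series $Q\{\phi\}$ holds for a limit expansion exactly when it holds at all points of some member of the ultrafilter.

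\subsection{Auxiliary polynomials}
This subsection is purely algebraic. Fix equations $\Omega_1,\dots,\Omega_l$ over $K$, each in one unknown, of orders $n_1,\dots,n_l$. Fix also integers $p\ge0$ and $\mu_1,\dots,\mu_l$. Let $\cA$ be a commutative $K$-algebra and let $\phi_i=\sum_{j\ge-p}c_{i,j}s^j\in\cA((s))$ satisfy
\begin{equation}\label{datum}
\Omega_i\{\phi_i\}=0,\qquad s^{-k}(\Omega_i)_{w_k}\{\phi_i\}\in s^{\mu_i}\cA[[s]]\quad(0\le k\le n_i).
\end{equation}
Let $\beta_{i,k}$ be the coefficient of $s^{\mu_i}$ in the last series. With the notation $(x)_k=x(x-1)\cdots(x-k+1)$, define the indicial polynomials
\[
L_i(x)=\sum_k\beta_{i,k}(x)_k,\qquad L=L_1\cdots L_l .
\]

\begin{proposition}\label{aux}
Let $y=(y_1,\dots,y_n)$ be $n\ge1$ distinct variables $w_{i,k}$, and put $t=1+\sum n_i$. Assume that any $n-1$ elements of $\cA$ are algebraically dependent over $K$. Then for every $\epsilon>0$ there are positive integers $m_1,\dots,m_t$ and nonzero $Q_\nu\in K[y]$ with $\deg Q_\nu\le m_\nu$ having the following property. If $\fp$ is a prime of $\cA$ modulo which $L$ is not the zero polynomial, then
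\[
\ord_s\big(Q_\nu\{\phi\}\bmod\fp\big)\ge m_\nu/\epsilon\quad\text{for some }\nu .
\]
\end{proposition}

\begin{proof}
For $n=1$ the hypothesis means that $\cA=0$, and there is nothing to prove. Let $n\ge2$. Put $D=\sum\deg\Omega_i$ and $B=D(p+\max n_i)$, and choose an integer $N_0>B+\max(|\mu_i|+2n_i)$.

Fix $N\ge N_0$. Let $R\subset\cA$ be the $K$-algebra generated by the $c_{i,j}$ with $j\le N$, and let $R_e$ be the span of the monomials of degree at most $e$ in them. By hypothesis $R$ has Krull dimension at most $n-2$. Hence
\begin{equation}\label{hilbert}
\dim_KR_e\le C_N(e+1)^{n-2}\qquad(e\ge0).
\end{equation}

\textbf{Step 1: the recursion.} Write $\phi_i=\phi_i^0+s^N\psi_i$, where $\phi_i^0=\sum_{j\le N}c_{i,j}s^j$ and $\psi_i=\sum_{j\ge1}\psi_{i,j}s^j$. With $\theta=s\,d/ds$, the $k$-th derivative of $s^N\psi_i$ is $s^{N-k}(N+\theta)_k\psi_i$.

Expand $\Omega_i\{\phi_i\}=0$ around $\phi_i^0$ by Taylor's formula. Every partial derivative of $\Omega_i$, evaluated at $\phi_i^0$, has order at least $-B$. By the choice of $N_0$, the terms of degree at least two in $\psi_i$ therefore carry a factor $s^{N+\mu_i+1}$. For the same reason, the series $s^{-k}(\Omega_i)_{w_k}\{\phi_i\}$ does not change modulo $s^{\mu_i+1}$ when $\phi_i$ is replaced by $\phi_i^0$. Thus the linear term is $s^{N+\mu_i}L_i(N+\theta)\psi_i$ plus terms carrying the factor $s^{N+\mu_i+1}$. Since $\psi_i$ is divisible by $s$, the remaining term $\Omega_i\{\phi_i^0\}$ is divisible by $s^{N+\mu_i+1}$ too. We obtain
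\[
L_i(N+\theta)\psi_i=s\,G_i(\psi_i,\theta\psi_i,\dots,\theta^{n_i}\psi_i).
\]
Here $G_i$ is a polynomial whose coefficients are power series with coefficients in $R_{\deg\Omega_i}$. The coefficients of $L_i$ also lie in $R_{\deg\Omega_i}$. Consequently $L(N+j)\in R_D$, and $L(N+j)\psi_{i,j}$ is a sum of terms
\begin{equation}\label{terms}
g\,\psi_{i,j_1}\cdots\psi_{i,j_k},\qquad g\in R_D,\quad k\ge0,\quad j_1+\dots+j_k<j .
\end{equation}

\textbf{Step 2: denominators.} Put
\[
\Delta_j=\prod_{h=1}^jL(N+h)^{\lfloor j/h\rfloor},\qquad
\sigma_j=\sum_{h=1}^j\lfloor j/h\rfloor\le j(1+\log j).
\]
We claim that $\Delta_j\psi_{i,j}\in R_{D\sigma_j}$. Suppose $j_1+\dots+j_k<j$. The inequality $\sum_a\lfloor j_a/h\rfloor\le\lfloor j/h\rfloor$ gives
\[
\Delta_j=L(N+j)\,\Delta_{j_1}\cdots\Delta_{j_k}\,\Pi,
\]
where $\Pi$ is a product of $\sigma_j-1-\sum\sigma_{j_a}$ factors $L(N+h)$. The claim follows from \eqref{terms} by induction on $j$. The same inequality then shows that
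\begin{equation}\label{products}
\Delta_M\,\psi_{i_1,j_1}\cdots\psi_{i_k,j_k}\in R_{D\sigma_M}\qquad\text{if }j_1+\dots+j_k\le M .
\end{equation}

\textbf{Step 3: counting conditions.} Let $b$ be the sum of $p$ and the highest order of a derivative occurring in $y$. Let $m$ be large and put $M=\lfloor m^{1+1/n}\rfloor$. For $Q\in K[y]$ of degree at most $m$, the series $s^{bm}Q\{\phi\}$ lies in $\cA[[s]]$. Its coefficient of $s^j$ is a sum of terms $g\,\psi_{i_1,j_1}\cdots\psi_{i_k,j_k}$ with $g\in R_m$ and $\sum j_a\le j$. By \eqref{products}, the first $M$ coefficients of
\[
E(Q)=\Delta_Ms^{bm}Q\{\phi\}
\]
lie in $R_{m+D\sigma_M}$.

Let $V_j$ be the set of these $Q$ with $E(Q)\in s^j\cA[[s]]$. For $a\in K$ we have $E(aQ)=a^\tau E(Q)$ and $a^\tau\equiv a\bmod s$. So $V_j$ is a $K$-vector space, and the coefficient of $s^j$ is a $K$-linear function on $V_j$ with kernel $V_{j+1}$. By \eqref{hilbert},
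\[
\dim V_0-\dim V_M\le C_NM(m+D\sigma_M+1)^{n-2}=O\big(m^{n-1/n}(\log m)^{n-2}\big).
\]
On the other hand, $\dim V_0=\binom{m+n}{n}$. For $m$ large we therefore have $V_M\ne0$ and $M-bm\ge m/\epsilon$. A nonzero $Q\in V_M$ then satisfies $\ord_s(Q\{\phi\}\bmod\fp)\ge m/\epsilon$ for every prime $\fp$ that contains none of $L(N+1),\dots,L(N+M)$.

\textbf{Step 4: avoiding the resonances.} Apply Step 3 with $N=N_0$ to obtain $Q_1,m_1,M_1$. Put $N_1=N_0+M_1$, apply Step 3 with $N=N_1$, and continue until $Q_t$ is constructed. Modulo $\fp$, the nonzero polynomial $L$ has fewer than $t$ roots. So one of the $t$ disjoint intervals $(N_{\nu-1},N_\nu]$ contains no integer root, and the corresponding $Q_\nu$ has the required order.
\end{proof}

\subsection{The GCD theorem}
Suppose now that $\bff$ is admissible and $\Omega_i[f_i]=0$ for each $i$. We say that a point has \emph{type} $(p,\mu_1,\dots,\mu_l)$ if the coefficients of the $\Omega_i$ are holomorphic there, the $f_i$ have poles of order at most $p$, and
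\[
\min_k\big(\ord\,(\Omega_i)_{w_k}[f_i]-k\big)=\mu_i\qquad(1\le i\le l).
\]

\begin{lemma}\label{count}
In the situation of Proposition \ref{aux}, let $\cS$ be a closed discrete set of points of type $(p,\mu_1,\dots,\mu_l)$. Suppose that some homomorphism of $K$-algebras $\cA\to\cB(\cS)$ takes $\phi$ to the expansion of $\bff$ along $\cS$. If no $Q_\nu[\bff]$ vanishes identically, then
\[
N(r,\cS)\le t\,C_y\,\epsilon\,T(r)+S(r).
\]
\end{lemma}

\begin{proof}
Let $\cS_0$ be the set of points of $\cS$ where $\ord Q_\nu[\bff]<m_\nu/\epsilon$ for every $\nu$. If $\cS_0$ is not negligible, choose a prime of $\cB(\cS_0)$ and pull it back to a prime $\fp$ of $\cA$. By the definition of the type, each $L_i$ is nonzero modulo $\fp$, and hence so is $L$. Moreover, every $Q_\nu\{\phi\}$ has order less than $m_\nu/\epsilon$ modulo $\fp$. This contradicts Proposition \ref{aux}, so $\cS_0$ is negligible.

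By \eqref{height} and the first main theorem, the zeros of $Q_\nu[\bff]$ of order at least $m_\nu/\epsilon$ have counting function at most $C_y\epsilon T(r)+S(r)$. Summing over $\nu$ gives the lemma.
\end{proof}

\begin{theorem}[The GCD theorem]\label{gcd}
Let $\bff$ be admissible with $n=\trdeg_KK\langle\bff\rangle$ finite. Let $\cS$ be a closed discrete set that is not negligible and on which the orders of the poles of $\bff$ are bounded. Then some limit expansion of $\bff$ along $\cS$ has at least $n-1$ parameters.
\end{theorem}

\begin{proof}
We may assume that $n\ge2$. Let $\Omega_i$ be an irreducible equation of least order for $f_i$. Then $(\Omega_i)_{w_{n_i}}[f_i]\not\equiv0$. By \eqref{shrink} we may shrink $\cS$ so that all its points have the same type.

Let $\cA\subset\cB(\cS)$ be the $K$-algebra generated by the $c_{i,j}$. Then \eqref{datum} holds. Suppose that every limit expansion has at most $n-2$ parameters. Then any $n-1$ elements of $\cA$ are algebraically dependent modulo every prime of $\cB(\cS)$, and hence are algebraically dependent.

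Choose $y$ so that the corresponding derivatives of the $f_i$ form a transcendence basis of $K\langle\bff\rangle$ over $K$. No nonzero $Q\in K[y]$ vanishes on $\bff$. So Lemma \ref{count} applies for every $\epsilon>0$, and $\cS$ is negligible. This is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{stable}}

Ordinary points are stable, by the implicit function theorem and the continuous dependence of solutions on initial data. So the non-stable points form a closed discrete set $\cS$. Suppose that $\cS$ is not negligible. We discard the poles of the coefficients of $\Omega$ and use \eqref{shrink} to make the orders of $f$ and of $\Omega_{w_n}[f]$ constant on $\cS$. Either the first order is negative or the second is positive.

Let $\phi$ be a limit expansion with at least $n-1$ parameters, given by Theorem \ref{gcd}. The series $\phi$ and $\Omega_{w_n}\{\phi\}$ have the same orders as above, so $\ord_s$ is nontrivial on $F_\phi$. By Lemma \ref{param}, $\phi$ has exactly $n-1$ parameters and satisfies no equation of order less than $n$. Hence $f\mapsto\phi$, $a\mapsto a^\tau$ defines an isomorphism of differential fields from $F=K\langle f\rangle$ onto $F_\phi$. Both are the field of fractions of $K[w_0,\dots,w_n]/(\Omega)$.

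Let $\cO\subset F$ correspond to $\cO_\phi$. This valuation ring is closed under differentiation, and its residue field has transcendence degree $n-1$ over $K$. It is thus a prime divisor of $F/K$. By \cite[Ch.~VI, \S14]{ZS}, it is a localization of a finitely generated $K$-algebra. After inverting a common denominator of the derivatives of the generators, we obtain a differential subring $K[u_1,\dots,u_k]\subset\cO$ with field of fractions $F$. So we have identities
\begin{equation}\label{system}
u_i'=V_i(u),\qquad f=\frac{G(u)}{H(u)},\qquad u_i=\frac{G_i[f]}{H_i[f]},
\end{equation}
where $V_i,G,H$ are polynomials over $K$ and $G_i,H_i\in K[w_0,\dots,w_n]$.

Since $u_i\in\cO$, the order of $H_i\{\phi\}$ is finite and does not exceed that of $G_i\{\phi\}$. This condition involves finitely many coefficients. Hence all the $u_i$ are holomorphic at the points of a member of the ultrafilter, which is not negligible. Among these points choose $z_0$ at which the coefficients of the $V_i$ are holomorphic. Choose a disc $\Delta$ centred at $z_0$ such that these coefficients and $u$ are holomorphic near $\overline\Delta$. Finally, choose an ordinary point $z_1\in\Delta$ at which all coefficients in \eqref{system} are holomorphic and the functions $H(u)$ and $H_i[f]$ do not vanish.

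Let $\tilde f$ be a germ of solution at $z_1$ whose $n$-jet is close to that of $f$, and put $\tilde u_i=G_i[\tilde f]/H_i[\tilde f]$. After clearing the denominators $H_i$ and $\Omega_{w_n}$, the first two identities in \eqref{system} are consequences of the equation $\Omega=0$. They therefore hold for $\tilde u$ and $\tilde f$. Thus $\tilde u$ solves the holomorphic system $\tilde u'=V(\tilde u)$ with initial value close to $u(z_1)$, and so it extends holomorphically to $\Delta$. Then $\tilde f=G(\tilde u)/H(\tilde u)$ is meromorphic in $\Delta$. This shows that $z_0\in\cS$ is stable, a contradiction. \qed

\section{Proof of Theorem \ref{reduce} and Corollary \ref{structure}}

\begin{proof}[Proof of Theorem \ref{reduce}]
Let $Q_0\in K[w_0,\dots,w_{n-1}]$ be the resultant of $\Omega$ and $\Omega_{w_n}$ with respect to $w_n$. It is nonzero because $\Omega$ is irreducible. A solution $f$ with $Q_0[f]\not\equiv0$ has $\Omega_{w_n}[f]\not\equiv0$.

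By \eqref{height} there is an integer $J$, depending only on $\Omega$ and $\epsilon$, with the following property. For every such admissible $f$, the poles of $f$ of order greater than $J$ and the zeros of $\Omega_{w_n}[f]$ of order greater than $J$ together have counting function at most $\frac\epsilon3T(r)+S(r)$. Apart from poles of the coefficients, every other pole of $f$ has exact order $p$ and type $(p,\mu)$ for some pair with
\[
1\le p\le J,\qquad -(J+n)\deg\Omega-n\le\mu\le J .
\]
Let $k$ be the number of these pairs.

For each pair put $\phi=\sum_{j\ge-p}c_js^j$, where the $c_j$ are indeterminates. Let $\cA_{p,\mu}$ be the quotient of $K[c_{-p}^{-1},c_{-p},c_{-p+1},\dots]$ by the relations expressing \eqref{datum}. Modulo any prime of $\cA_{p,\mu}$, the series $\phi$ is a formal solution with a pole. It is not principal, so it has at most $n-2$ parameters. Hence any $n-1$ elements of $\cA_{p,\mu}$ are algebraically dependent over $K$.

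Apply Proposition \ref{aux} to each $\cA_{p,\mu}$, with $y=(w_0,\dots,w_{n-1})$ and with $\epsilon/(3k(n+1)C_y)$ in place of $\epsilon$. Let $Q$ be the product of $Q_0$ and all the polynomials obtained. This construction does not involve $f$.

Now let $f$ be an admissible solution with $Q[f]\not\equiv0$, and let $\cS_{p,\mu}$ be the set of its poles of exact order $p$ and type $(p,\mu)$. The Laurent coefficients of $f$ define a homomorphism $\cA_{p,\mu}\to\cB(\cS_{p,\mu})$. Lemma \ref{count} gives $N(r,\cS_{p,\mu})\le\frac{\epsilon}{3k}T(r)+S(r)$. Summing, we obtain $N^{(1)}(r,f)\le\frac{2\epsilon}3T(r)+S(r)$, as required.

If $f$ has differential order $n$, then $Q[f]\not\equiv0$ for every $\epsilon$, so its poles are negligible. This proves the last assertion.
\end{proof}

\begin{proof}[Proof of Corollary \ref{structure}]
Let $f$ be an admissible solution. From $af^D=-\Omega^*[f]$ and the lemma on the logarithmic derivative we get
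\begin{align*}
D\,m(r,f)&\le(D-1)\,m(r,f)+S(r),\\
D\,N(r,f)&\le(D-1)\big(N(r,f)+nN^{(1)}(r,f)\big)+S(r).
\end{align*}
Therefore
\begin{equation}\label{clunie}
T(r,f)\le nD\,N^{(1)}(r,f)+S(r).
\end{equation}

If there is no admissible solution, the empty list will do. Otherwise, let $I$ be the ideal of differential polynomials over $K$ that vanish on all admissible solutions. By the Ritt--Raudenbush theorem \cite[Ch.~I]{Ri}, $I$ is an irredundant intersection of prime differential ideals $\fp_1,\dots,\fp_k$. Each admissible solution is a zero of one of them. Let $\Omega_j\in\fp_j$ be irreducible of least order $n_j$. Then (i) holds.

We claim that no nonzero $Q$ of order less than $n_j$ vanishes on all the admissible zeros of $\fp_j$. Indeed, choose $G\in\bigcap_{i\ne j}\fp_i$ outside $\fp_j$. Such a $Q$ would give $QG\in I\subset\fp_j$, although neither factor lies in $\fp_j$. Taking $Q=1$, the same argument shows that $\fp_j$ has admissible zeros. An admissible function is not algebraic over $K$, so $n_j\ge1$.

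By the claim, \eqref{clunie} and Theorem \ref{reduce} with $\epsilon=1/(2nD)$, the equation $\Omega_j$ has a principal solution $\phi$. By Lemma \ref{param}, $\phi$ satisfies no equation of order less than $n_j$. It is therefore a generic zero of the general component of $\Omega_j$, which is $\fp_j$ \cite[Ch.~II]{Ri}. Since $\Omega\in\fp_j$, this proves (ii). Finally, $\phi$ has $n_j-1$ parameters, so $n_j\le d+1$.
\end{proof}

\section{Proof of Theorem \ref{binomial}}

Write $P=\sum_{k\le D}a_kw^k$ with $a_D\ne0$ and $D\ge2$. Let $\phi=\sum_{j\ge-p}c_js^j$ be a formal solution with a pole of order $p$. The leading terms give
\[
p(D-1)=n,\qquad a_Dc_{-p}^{D-1}=(-p)_n .
\]
For $j>-p$, the equation expresses $L(j)c_j$ as a polynomial in the earlier coefficients, where
\[
L(x)=(x)_n-(-1)^n(p+1)\cdots(p+n).
\]
For real $x$ with $-p-1<x<p+n$ we have $|(x)_n|<(p+1)\cdots(p+n)$, and $(x)_n$ is increasing for $x\ge n$. So the only possible real root of $L$ beyond $-p-1$ is $p+n$, and it is a root exactly when $n$ is even.

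Thus $\phi$ has at most one parameter, and the equations $\Omega_j$ of Corollary \ref{structure} have order at most two. It remains to exclude order two. Suppose that $\phi$ has one parameter and solves a nonzero equation $\Omega_j\in K[w_0,w_1,w_2]$. Then $n\ge4$ is even, the $c_j$ with $j<p+n$ lie in the algebraic closure $\overline K$, and $h=c_{p+n}$ is transcendental over $K$. Put $e=2p+n$ and $A=(-p)_n$.

\textbf{Step 1: passing to the homogeneous equation.} Let $\lambda$ be an indeterminate, and let $\phi_\lambda$ be $\lambda^p\phi(\lambda s)$ with $h$ replaced by $\lambda^{-e}h$. It solves
\[
w^{(n)}=\sum_k\lambda^{p(D-k)}a_k^\tau(\lambda s)\,w^k .
\]
Its coefficients up to that of $s^{p+n}$ lie in $\overline K[h,\lambda]$. By the recursion, so do all the others. Setting $\lambda=0$ gives $c_{-p}u_\eta$, where $\eta=h/c_{-p}$ and
\[
u_\eta=s^{-p}(1+\eta s^e+\cdots)
\]
solves
\begin{equation}\label{homog}
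u^{(n)}=Au^D .
\end{equation}
The recursion shows that $s^pu_\eta$ is a power series in $\eta s^e$ with rational coefficients.

Give $w_k$ the weight $p+k$. The same substitution in $\Omega_j\{\phi\}=0$ shows that $c_{-p}u_\eta$ is annihilated by the part of $\Omega_j$ of top weight, its coefficients being regarded as constants. Hence the field $\overline K(u_\eta,u_\eta',\dots)$ has transcendence degree at most two over $\overline K$.

\textbf{Step 2: the first integral.} As in \cite{ELN}, we use that $n$ is even. There is a polynomial $H$ in $u,\dots,u^{(n-1)}$, homogeneous of weight $e$, with $H'=u'(u^{(n)}-Au^D)$. By homogeneity, $H$ takes the value $\gamma\eta$ on $u_\eta$ for some $\gamma\in\QQ$.

To compute $\gamma$, evaluate $H$ on $s^{-p}+\eta s^x$ modulo $\eta^2$. The result is $\eta\gamma(x)s^{x-p-n}$, where $\gamma(x)$ is a polynomial in $x$. The formula for $H'$ gives $(x-p-n)\gamma(x)=-pL(x)$. Hence $\gamma=-pL'(p+n)\ne0$.

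It follows that $\eta$ belongs to the field of Step 1. So $u_\eta$ and $u_\eta'$ are algebraically dependent over $\overline K(\eta)$. After rescaling $s$, the series $u=u_1\in\QQ((s))$ and its derivative are algebraically dependent over a field of constants, and therefore over $\QQ$.

\textbf{Step 3: a contradiction.} The field $\CC(u,u',\dots)$ is now the function field of a smooth projective curve $C$. The derivation is a rational vector field $v$ on $C$, and $H=\gamma\ne0$ on $C$.

Suppose that $v$ has a pole of order $k\ge1$. In a suitable local parameter $t$ we have $v=d/ds$ with $s=t^{k+1}$. Since $u$ and its derivatives generate the function field, the expansion of $u$ in powers of $s$ has a smallest non-integral exponent $x$. If $u$ is finite at the point, the left side of \eqref{homog} contains a term $s^{x-n}$ and the right side does not. If $u$ has a pole, its leading exponent must be $-p$, and comparing the coefficients of $s^{x-n}$ gives $L(x)=0$. Both cases are impossible. So $v$ is holomorphic.

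Suppose that $v$ has a zero. At that point $v$ does not increase orders of poles, so \eqref{homog} shows that $u$ is finite. Then all the derivatives of $u$ vanish there, and by \eqref{homog} so does $u$. This gives $H=0$, which is false.

Hence $C=\CC/\Lambda$, and $u$ is an elliptic function of $s$ whose full lattice of periods is $\Lambda$. Let $\zeta=e^{2\pi i/(2p+n)}$. At any pole $s_0$, the recursion shows that $s^pu(s_0+s)$ is a power series in $s^{2p+n}$. So
\begin{equation}\label{rot}
u(s_0+\zeta s)=\zeta^{-p}u(s_0+s).
\end{equation}
Therefore $\zeta\Lambda=\Lambda$, which forces $2p+n\le6$. This leaves only $n=4$ and $p=1$.

Comparing \eqref{rot} at $s_0$ and at $0$ shows that $(1-\zeta)s_0\in\Lambda$. As $\zeta$ is a primitive sixth root of unity, $1-\zeta=\zeta^{-1}$, and so $s_0\in\Lambda$. Thus $u$ has a single simple pole on $C$, which is impossible. \qed

\section{Proof of Theorem \ref{zeros}}

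(a) Suppose that the common zeros are not negligible. By \eqref{shrink} we may pass to a non-negligible subset on which $f$ and $g$ vanish to constant orders. In any limit expansion $(\phi_1,\phi_2)$ along this subset, each $\phi_i$ has finite positive order. By Lemma \ref{param}, $\phi_i$ has at most $n_i-1$ parameters. So the pair has at most $n_1+n_2-2$, contrary to Theorem \ref{gcd}.

(b) Let $\delta$ be the derivation of $K[w_0,\dots,w_{n-1}]$ that extends the derivation of $K$, with $\delta w_k=w_{k+1}$ for $k<n-1$ and $\delta w_{n-1}=P$. Then $G[f]'=(\delta G)[f]$. Suppose that the set in question is not negligible, and let $\phi\in\kappa[[s]]$ be a limit expansion along it with at least $n-1$ parameters.

By the differential equation, all the coefficients of $\phi$ lie in $K(x)$, where $x=(\phi(0),\dots,\phi^{(n-1)}(0))$. We have $G(x)=(\delta G)(x)=0$. Since $\trdeg_KK(x)\ge n-1$, the point $x$ is a generic zero of an irreducible factor $G_1$ of $G$. As $G$ is square-free, the product rule gives $(\delta G_1)(x)=0$. Hence $G_1$ divides $\delta G_1$.

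The logarithmic derivative of $G_1[f]\not\equiv0$ is then a differential polynomial in $f$. So $G_1[f]$ has no zeros away from the poles of $f$ and a negligible set. But $G_1(x)=0$ means that $G_1[f]$ vanishes on a member of the ultrafilter. This contradiction completes the proof. \qed

\end{document}
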